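\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lw}{\mathcal{L}}
\newcommand{\Rw}{\mathcal{R}}

\begin{document}

\title{Tight Bounds for Byzantine-tolerant Routing\\ in Peer-to-peer Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how many messages it takes to deliver one bit across a sparse
overlay network when an adversary controls a constant fraction of the
nodes. For networks of bounded degree, the answer is $\Theta(\log^2 n)$.
For every $\alpha<1/2$ and $\eta>0$ we give a bounded-degree network and a
deterministic routing scheme such that, whichever $f\le\alpha n$ nodes are
Byzantine, all but $\eta f$ of the correct nodes can reach one another with
$O(\log^2 n)$ messages in $O(\log n)$ rounds. We prove a matching lower
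bound for every bounded-degree network and every deterministic scheme that
keeps a constant fraction of the nodes in contact. We also obtain matching
bounds for all degrees up to $2^{\sqrt{\log n}}$ and for randomized
schemes. The best previous construction had an unspecified polylogarithmic
cost and was built from high-dimensional expanders. Ours needs only
ordinary expanders.
\end{abstract}

\section{Introduction}

A peer-to-peer system entrusts its traffic to machines that nobody vouches
for. Some of them will drop messages and some will forge them. Each machine
can afford only a few neighbors, so a typical message passes through many
hands. We would like to know the least that such a system must pay for
reliable delivery.

Aspnes, Diamadi and Shah~\cite{ADS} studied the message complexity of
routing in overlay networks with random crash failures. Their lower bounds
cover only greedy routing without failures, and they proposed Byzantine
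failures as a subject for future work. We take up that subject in a strong
form. The adversary picks the faulty nodes after seeing the network, and
the designer may use any topology and any routing algorithm. A correct node
can be surrounded by faulty ones, so a few nodes must be given up. This is
the \emph{almost-everywhere transmission} problem of Dwork, Peleg,
Pippenger and Upfal~\cite{DPPU}.

We determine its message complexity up to a constant factor. With $n$
nodes, degree $d$ between a large constant and $2^{\sqrt{\log n}}$, and
error probability $\delta\le1/10$, the cost of one transmission is of order
\begin{equation}\label{eq-B}
B(n,d,\delta)=\frac{\log n}{\log d}\cdot
\min\left\{\log n,\ \log\frac{\log n}{\delta}\right\}.
\end{equation}
Here $\log$ is to base 2, and the minimum is $\log n$ when $\delta=0$.
Bounded degree thus costs $\Theta(\log^2n)$ messages with no error, and
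$\Theta(\log n\log\log n)$ with constant error. The lower bound
(Theorem~\ref{thm-lower}) holds for any positive fraction of faults. The
upper bound (Theorem~\ref{thm-upper}) tolerates any fraction below one
half. It gives up fewer correct nodes than there are faults, and its
delivery time is within a constant factor of the smallest possible
diameter.

Section~\ref{sec-approach} sets out the model and the main ideas, and
Section~\ref{sec-related} compares them with earlier systems.
Section~\ref{sec-routing} proves the lower bound, and proves the upper
bound for a special family of networks with a small fraction of faults.
Section~\ref{sec-graphs} removes these two restrictions.
Section~\ref{sec-conclusions} lists what remains open.

\section{Our approach}
\label{sec-approach}

A network is an undirected graph on a set $V$ of $n$ nodes. Communication
proceeds in synchronous rounds. In a round a node may send any number of
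messages to its neighbors, and it knows which neighbor sent each message
it receives. A \emph{routing scheme} gives a protocol for each ordered pair
$(u,v)$, in which $u$ holds an input bit and $v$ outputs a bit. All nodes
know the network, the pair and the protocol, and they may share public
coins. We count the messages sent by correct nodes, in the worst case.

The adversary chooses a set $F$ of faulty nodes before the coins are
tossed. The correct nodes do not know $F$. The faulty nodes see everything,
including the coins, and behave arbitrarily. We call the coins \emph{bad}
for $(F,u,v)$ if some input and some behavior of $F$ make the output of $v$
differ from the input. A scheme \emph{serves} a set
$U\subseteq V\setminus F$ \emph{with error $\delta$} if, for all
$u,v\in U$, the coins are bad with probability at most $\delta$. The set
$U$ may depend on $F$, but not on the coins. A deterministic scheme has no
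coins and error $0$.

The two factors in (\ref{eq-B}) are a length and a width. A transmission
must travel a distance of about $\log n/\log d$. Wherever it is carried by
only $w$ nodes, random faults capture all of them with probability
$e^{-O(w)}$. For the lower bound we must show that these accidents cannot
all be blamed on a few senders and receivers. We do so by finding a stretch
of the route whose nodes are rarely used by either endpoint.

For the upper bound we identify the nodes with the elements of a group,
and link $g$ to $sg$ and to $gs$ for a few generators $s$. Left and right
multiplication commute. We can therefore scatter copies of a bit by random
left moves, so that they meet faults almost independently, and then move
all the copies in parallel by right moves.

The copies must be compared from time to time. A reliable comparison of $w$
copies costs a power of $w$, which we cannot afford at every step. We
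therefore compare small groups often and large groups rarely. Majority
voting at each level of this hierarchy would lose a constant factor per
level, because half of a group could capture all of it. We use a trimmed
mean instead. It erases small disturbances exactly and passes on large ones
in proportion to their size, so the losses have a bounded product.

\section{Current fault-tolerant networks}
\label{sec-related}

Dwork \emph{et al.}~\cite{DPPU} gave bounded-degree networks with efficient
protocols that tolerate $O(n/\log n)$ faults. Upfal~\cite{Upfal} tolerated
a constant fraction of faults with bounded degree, but with exponential
work. Chandran, Garay and Ostrovsky~\cite{CGO} gave efficient protocols for
a constant fraction of faults with polylogarithmic degree. Jayanti,
Raghuraman and Vyas~\cite{JRV} reached logarithmic degree and
polylogarithmic work.

The closest result to ours is due to Bafna and Minzer~\cite{BM}, who
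obtained bounded degree, a constant fraction of faults and polylogarithmic
work at the same time. They compose networks built from high-dimensional
expanders~\cite{BMV} with Upfal's network. Their protocols take
$\widetilde O(\log n)$ rounds, and a fraction $\epsilon$ of faults costs a
fraction $\mathrm{poly}(\epsilon)$ of the nodes. They allow faulty links,
which in bounded degree can be charged to their endpoints. Our scheme
brings the cost, the time and the number of lost nodes down to their
optimal orders. We are not aware of an earlier lower bound on the cost
beyond the one given by the diameter.

Byzantine-tolerant distributed hash tables usually route through groups of
nodes with a correct majority. The groups have logarithmic size
in~\cite{FS,FSY}. They have size $O(\log\log n)$ in~\cite{JPSYZ}, where
proof of work forces the faulty nodes into random positions. The degree of
these networks grows with $n$. For greedy routing on a ring without
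failures, the lower bound conjectured in~\cite{ADS} was proved, in a tight
form, by Dietzfelbinger and Woelfel~\cite{DW}.

Several of our ingredients are borrowed. Commuting left and right Cayley
edges were used to build locally testable codes in~\cite{DELLM,PK}.
Restoring a signal by majority is due to von Neumann~\cite{vN}, and
correcting larger errors at longer intervals is in the spirit of
G\'acs~\cite{Gacs}. Trimmed means come from approximate
agreement~\cite{DLPSW}. We also use Valiant's random intermediate
destination~\cite{Valiant}, Bracha's committees~\cite{Bracha} and Dolev's
attack on a cut~\cite{Dolev}. As in~\cite{BM}, our deterministic scheme is
obtained by fixing random choices.

\section{Routing}
\label{sec-routing}

We first collect a few tools. We then prove the lower bound, followed by
the upper bound.

\subsection{Tools}

Fix a pair $(u,v)$ and coins $\omega$. There are two fault-free executions,
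one for each input. Let $H(u,v,\omega)$ consist of $u$, $v$ and every node
that sends or receives a message in either of them. Put
$H(u,u,\omega)=\{u\}$.

\begin{lemma}\label{lem-cut}
Let $A$ be a set containing $u$, and let $1\le t<\mathrm{dist}(v,A)$.
Suppose that $u,v\notin F$ and that $F$ contains every node of
$H(u,v,\omega)$ at distance exactly $t$ from $A$. Then $\omega$ is bad for
$(F,u,v)$.
\end{lemma}
\begin{proof}
The nodes at distance $t$ form a layer that separates an inside, containing
$u$, from an outside, containing $v$. Give $u$ the input $0$. Let the nodes
of $H(u,v,\omega)$ in the layer send to the inside what they send in the
fault-free execution with input $0$, send to the outside what they send in
the one with input $1$, and send nothing else. Let all other nodes follow
the protocol. By induction on rounds, the inside sees the first execution,
the outside sees the second, and the rest of the layer hears nothing and
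stays silent. So $v$ outputs what it outputs in the second execution. This
is wrong either now or in that execution, which is also a possible behavior
of $F$.
\end{proof}

We will bound the sizes of exceptional sets with the following standard
facts. A \emph{walk operator} is a doubly stochastic matrix acting on real
functions on an $n$-element set.

\begin{lemma}\label{lem-mix}
Let $X$ be a subset and let $\gamma>0$.
\begin{enumerate}
\item[(a)] If $P$ is a sum of $t$ walk operators, then $P\one_X>\gamma$ at
no more than $t|X|/\gamma$ points.
\item[(b)] If $P$ is a walk operator of norm at most $\mu$ on functions of
mean zero, and $\gamma>|X|/n$, then $P\one_X\ge\gamma$ at no more than
$\mu^2|X|/(\gamma-|X|/n)^2$ points. This is at most $4\mu^2|X|/\gamma^2$
when $\gamma\ge2|X|/n$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the values of $P\one_X$ sum to $t|X|$. In (b), the squares of the
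values of $P\one_X-|X|/n$ sum to at most $\mu^2|X|$.
\end{proof}

We also need two known families of expanders. First, the Cayley graphs of
$\Gamma=\mathrm{SL}_2(\mathbb F_p)$, $p$ prime, with respect to the
matrices
$\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$
have a spectral gap bounded below independently of $p$. This is a
consequence of Selberg's theorem; see~\cite{Lubotzky}. Making the walk lazy
and taking a fixed power gives a symmetric multiset $S\subseteq\Gamma$ of
constant size, containing the identity, for which the walk operators
\[
\Lw\phi(g)=\E_{s\in S}\,\phi(sg),\qquad \Rw\phi(g)=\E_{s\in S}\,\phi(gs)
\]
have norm at most $\lambda=10^{-5}$ on functions of mean zero. (The two
operators are conjugate under $g\mapsto g^{-1}$.) They commute with each
other.

Second, for every $\mu>0$ there is a $c$ such that, for all large $n$, some
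$c$-regular graph on $n$ nodes has a walk operator of norm at most $\mu$ on
functions of mean zero~\cite{Alon}.

\subsection{Lower bounds}

Lemma~\ref{lem-cut} lets the adversary break a pair by capturing a thin
layer of its protocol. This is of little use if all pairs with the same
sender share the layer, since the scheme can then give up that sender. We
begin by finding layers that are not shared in this way.

\subsubsection{The middle of a route}

Fix a scheme on a network of degree at most $d$, and suppose that
$|H(u,v,\omega)|\le h$ always. Let
\[
\nu=n^{1/20},\qquad \rho=\lfloor\log_d\nu\rfloor-1,
\]
so that a ball of radius $\rho$ has at most $\nu$ nodes. Random nodes are
always uniform in $V$. Define
\[
A(u)=\Bigl\{x:\Pr_{v,\omega}[x\in H(u,v,\omega)]\ge1/\nu\Bigr\},\qquad
A'(v)=\Bigl\{x:\Pr_{u,\omega}[x\in H(u,v,\omega)]\ge1/\nu\Bigr\}.
\]
Each of these sets has at most $h\nu$ nodes. Also $u\in A(u)$ and
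$v\in A'(v)$.

Call a node \emph{heavy} if it lies in $A'(v)$ for more than $\nu^2$
choices of $v$, and \emph{light} otherwise. Call $(u,v)$ \emph{typical} if
$v$ is light and no light node of $A'(v)$ is within distance $\rho$ of
$A(u)$. For a typical pair, let $C(u,v,\omega)$ be the set of light nodes
of $H(u,v,\omega)$ whose distance from $A(u)$ is between $1$ and $\rho$.
For other pairs let it be empty.

\begin{lemma}\label{lem-middle}
\begin{enumerate}
\item[(a)] At most $nh/\nu$ nodes are heavy.
\item[(b)] A random pair is typical with probability at least $1-2h/\nu$.
Every typical pair has $\mathrm{dist}(v,A(u))>\rho$.
\item[(c)] Fix a node $x$ and one of $u,v$. If the other endpoint and the
coins are random, then $\Pr[x\in C(u,v,\omega)]\le1/\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $\sum_v|A'(v)|\le nh\nu$.

For (b), fix $u$. At most $h\nu^2$ nodes are within distance $\rho$ of
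$A(u)$, and each light one is in $A'(v)$ for at most $\nu^2$ choices of
$v$. So the pair fails to be typical with probability at most
$h/\nu+h\nu^4/n\le2h/\nu$. In a typical pair, $v$ is itself a light node of
$A'(v)$, which gives the second claim.

For (c), observe that $C(u,v,\omega)$ is a subset of $H(u,v,\omega)$ that
avoids both $A(u)$ and $A'(v)$.
\end{proof}

\subsubsection{Putting the pieces together}

\begin{theorem}\label{thm-lower}
Fix $\alpha,\beta\in(0,1)$. Let $n$ be large, let
$2\le d\le2^{\sqrt{\log n}}$, and let $0\le\delta\le1/10$. Suppose that a
scheme on an $n$-node network of degree at most $d$ serves at least
$\beta n$ nodes with error $\delta$ whenever $|F|\le\alpha n$. Then it
sends $\Omega(B(n,d,\delta))$ messages in some fault-free execution,
however long its messages may be.
\end{theorem}
\begin{proof}
Let $b=32/\beta^2$. By taking the majority of a constant number of
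independent runs, we may assume that $2b\sqrt{2\delta}<1/2$. Let $W$ bound
the number of messages in a fault-free execution. We may assume
$W\le\log^2n$, and we take $h=4W+2$. For each $F$ with $|F|\le\alpha n$,
fix a served set $U(F)$ of at least $\beta n$ nodes.

Let $F$ contain all heavy nodes, and each light node independently with
probability $\alpha/2$. By Lemma~\ref{lem-middle}(a), $|F|\le\alpha n$ with
probability $1-o(1)$.

Say that a typical pair, with given coins, is \emph{cut} if for some
$1\le t\le\rho$ all nodes of $H(u,v,\omega)$ at distance $t$ from $A(u)$
are in $F$. This event depends only on $F\cap C(u,v,\omega)$. At least
$\rho/2$ of these $\rho$ disjoint layers have at most $w=2h/\rho$ nodes. So
the pair is cut with probability at least
\[
1-\exp\Bigl(-\frac\rho2(\alpha/2)^w\Bigr)\ \ge\
q:=\min\Bigl\{\frac12,\ \frac\rho4(\alpha/2)^w\Bigr\}.
\]
Let $N=\lceil b/q\rceil$. We claim that
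\begin{equation}\label{eq-N}
N>\nu^{1/5}\quad\text{or}\quad N^2\delta\ge1/2.
\end{equation}

Suppose that $N\le\nu^{1/5}$. Choose random nodes
$u_1,\dots,u_N,v_1,\dots,v_N$ and coins $\omega_{ij}$, all independent of
each other and of $F$. Put $C_{ij}=C(u_i,v_j,\omega_{ij})$. Given two
different index pairs, the second has an endpoint that the first does not
use. Conditioning on everything except that endpoint and the coins of the
second pair, Lemma~\ref{lem-middle}(c) shows that their two sets meet with
probability at most $h/\nu$. So with probability at least
$1-3N^4h/\nu=1-o(1)$, all $N^2$ pairs are typical and the sets $C_{ij}$ are
disjoint.

For any such sample, the pairs are cut independently. The probability that
there are index sets $I,J$, each of size at least $\beta N/2$, with no cut
pair in $I\times J$ is then at most
\[
4^N\exp(-q\beta^2N^2/4)\le4^Ne^{-8N}.
\]
On the other hand, fix any $F$ with $|F|\le\alpha n$. By the Chernoff
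bound, $U(F)$ contains $u_i$ for at least $\beta N/2$ indices $i$, and
$v_j$ for at least $\beta N/2$ indices $j$, except with probability
$2e^{-\beta N/8}\le2e^{-8}$.

It follows that with probability at least $1/2$ we have $|F|\le\alpha n$
and some cut pair has both ends in $U(F)$. The coins of that pair are bad,
by Lemmas~\ref{lem-cut} and~\ref{lem-middle}(b). But given $F$ and the
sampled nodes, the probability that some pair in $U(F)$ has bad coins is at
most $N^2\delta$. This proves (\ref{eq-N}).

Since $N\le2b/q$, we get
$q\le2b\max\{\nu^{-1/5},\sqrt{2\delta}\}<1/2$. Hence
$q=(\rho/4)(\alpha/2)^w$, and
\[
(2/\alpha)^w\ \ge\ \frac{\rho}{8b}\min\{\nu^{1/5},(2\delta)^{-1/2}\}.
\]
Our assumption on $d$ gives $\rho=\Theta(\log n/\log d)$ and
$\log\rho\ge\frac13\log\log n$. Therefore
$w=\Omega(\min\{\log n,\log\log n+\log(1/\delta)\})$, and the theorem
follows from $4W+2=\rho w/2$.
\end{proof}

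\subsection{Upper bounds}

In this section the node set is $\Gamma=\mathrm{SL}_2(\mathbb F_p)$, and
$n=|\Gamma|$ is large. For $j\ge1$, the network $G_j$ has two kinds of
edges:
\begin{itemize}
\item \emph{left edges} from $g$ to $sg$, for $s\in S$;
\item \emph{right edges} from $g$ to $gs$, where $s$ is a product of $j$
elements of $S$.
\end{itemize}
The degree is at most $2|S|^j$. Since $S$ contains the identity, the right
edges include those with $s\in S$, which we call \emph{short}. The reader
interested only in bounded degree may take $j=1$.

Paths may repeat nodes and use loops. A \emph{word} is a sequence
$a=(s_1,\dots,s_\ell)$ of elements of $S$, and a random word of given
length is uniform. From a node $g$, the word traces a left path ending at
$ag=s_\ell\cdots s_1g$ and a right path ending at $ga=gs_1\cdots s_\ell$.

Messages carry values in $\{0,1/Q,\dots,1\}$, for an integer $Q$ chosen
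below. Each protocol follows a schedule that is fixed by its coins, and a
missing or malformed message is read as $0$. We delete empty rounds, so no
protocol has more rounds than messages. A node that plays several roles
keeps them separate. The median of an even number of values is the lower of
the two middle ones.

Throughout, $F$ has $f\le\epsilon n$ nodes, where $\epsilon\le10^{-5}$ is a
constant fixed in Section~\ref{sec-cables}. We will define several
exceptional sets. They depend on $F$ but not on the coins, and the
protocols never refer to them.

\subsubsection{Guarding a path}

Forwarding along a path succeeds if the path avoids $F$. Our first step
replaces $F$ by a set that is $M$ times smaller, at a cost polynomial in
$M$.

\begin{lemma}\label{lem-guard}
There is a set $D^*\supseteq F$ with $|D^*|\le43f$, and for each $M\ge2$
there is a set $X(M)$ with $|X(M)|\le f/M$, such that the following holds.
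For every path of $t$ left or short right edges there is a deterministic
protocol, depending only on the path and $M$, that uses $M^{O(1)}(t+1)$
messages. It delivers any value from the first node to the last, provided
that the path avoids $X(M)$ and both ends are outside $D^*$.
\end{lemma}
\begin{proof}
We construct protocols $\Pi_i$ and sets $X_i,D_i$ such that $\Pi_i$
succeeds on every path that avoids $X_i$ and has its ends outside $D_i$.
Let $\Pi_0$ be plain forwarding, with $X_0=D_0=F$. In the step from $i$ to
$i+1$, all words have length $\ell=2^i$.

\emph{The sets.} The \emph{corner} of $(a,b)$ at $g$ is the path that
follows $b$ on the right from $ag$ to $agb$, and then undoes $a$ on the
left to reach $gb$. Say that $(a,b)$ is \emph{spoiled} at $g$ if this
corner meets $X_i$ or has an end in $D_i$. Let $X_{i+1}$ be the set of
nodes at which more than $1/100$ of the pairs are spoiled. Let $D_{i+1}$
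consist of $D_i$ and all nodes from which more than $1/10$ of the words
trace a left path that meets $X_i$.

\emph{The protocol.} The \emph{left cloud} of $g$ has one slot at $ag$ for
each word $a$. The \emph{right cloud} has one slot at $gb$ for each word
$b$. The first node $x$ of the path sends its value to each slot of its
left cloud, using $\Pi_i$ along the left path.

To cross an edge from $g$ to $g'$, every slot $a$ of the left cloud of $g$
sends its value by $\Pi_i$ to every slot $b$ of the right cloud of $g'$. If
$g'=gs$, it uses the edge from $ag$ to $ag'$ followed by the corner at
$g'$. If $g'=sg$, it uses the corner at $g$ followed by the edge from $gb$
to $g'b$. Each receiving slot takes the median. The right cloud of $g'$
then refills the left cloud of $g'$ in the same way, along the reversed
corners at $g'$.

Finally, the slots of the left cloud of the last node $y$ send their values
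to $y$ by $\Pi_i$ along their left paths, and $y$ takes the median.

\emph{Correctness.} Suppose that the path avoids $X_{i+1}$ and that
$x,y\notin D_{i+1}$. Call a slot \emph{informed} if its node is outside
$D_i$ and it holds the value sent by $x$. We show that at least $3/4$ of
the slots of each successive cloud are informed. For the first cloud the
fraction is at least $1-1/10-1/100$.

In a transfer between clouds, $\Pi_i$ succeeds for every pair $(a,b)$ that
is spoiled at neither $g$ nor $g'$. This leaves out at most $1/50$ of the
pairs. So for at least $9/10$ of the receiving slots, at most $1/5$ of
their pairs are left out. Such a slot is outside $D_i$ and gets the right
value from a fraction at least $3/4-1/5>1/2$ of the senders, so it is
informed. At the end, $y$ gets the right value from a fraction at least
$3/4-1/10>1/2$ of the slots.

\emph{Sizes.} We show by induction that $|X_i|\le2^{1-2^i}f$ and
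$|D_i|\le43f$. By Lemma~\ref{lem-mix}(a), $|D_{i+1}|\le
|D_i|+10(\ell+1)|X_i|$. The bound on $D_{i+1}$ follows because the sum of
$10(\ell+1)2^{1-\ell}$ over $\ell=1,2,4,\dots$ is less than $42$.

The fraction of pairs spoiled at $g$ is at most
\[
\sum_{t=0}^{\ell}(\Lw^\ell\Rw^t+\Lw^t\Rw^\ell)\one_{X_i}(g)
+\Lw^\ell\one_{D_i}(g)+\Rw^\ell\one_{D_i}(g).
\]
If this exceeds $1/100$, then one of the first $2\ell+2$ terms exceeds
$1/(400(\ell+1))$, or one of the last two exceeds $1/400$. Every operator
here has norm at most $\lambda^\ell$ on functions of mean zero. As
$\epsilon\le10^{-5}$, each threshold is at least twice the density of the
corresponding set. Lemma~\ref{lem-mix}(b) now gives
\[
|X_{i+1}|\le8\cdot400^2\lambda^{2\ell}\bigl((\ell+1)^3+43\bigr)f
\le2^{1-2\ell}f.
\]

\emph{Cost.} If $\Pi_i$ uses at most $c_i(t+1)$ messages on a path of $t$
edges, we may take
$c_{i+1}=4(\ell+1)|S|^{2\ell}c_i\le(8|S|^2)^\ell c_i$. Thus
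$c_i\le(8|S|^2)^{2^i}$. Given $M$, take the least $i$ with
$2^{1-2^i}\le1/M$, and use $\Pi_i$ with $X(M)=X_i$. Then $2^i=O(\log M)$
and $c_i=M^{O(1)}$. Let $D^*$ be the union of the increasing sets $D_i$.
\end{proof}

\subsubsection{Short-distance transmissions}

Over a short distance, random detours make the exceptional set
exponentially small at polynomial cost. We say that a transmission
\emph{works} if its coins are such that every value is delivered, whatever
the faulty nodes do.

\begin{lemma}\label{lem-short}
There are an absolute constant $\kappa\in\mathbb N$, a set $D\supseteq F$
with $|D|\le130f$, and for each integer $L\ge2$ a set $Y_L$ with
$|Y_L|\le e^{-10L}f$, such that the following holds. For every left path of
at most $2L$ edges there is a randomized transmission between its ends that
uses at most $L^\kappa$ messages. If the path avoids $Y_L$ and its ends are
outside $D$, the transmission works with probability at least $1-e^{-10L}$.
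\end{lemma}
\begin{proof}
Write $X=X(L^3)$. Let $D$ consist of $D^*$ and all nodes $x$ such that
$\sum_{t=0}^L\Rw^t\one_X(x)>1/100$ for some $L\ge2$. By
Lemma~\ref{lem-mix}(a),
\[
|D|\le43f+100f\sum_{L\ge2}(L+1)/L^3\le130f.
\]
Let $Y_L=\{z:\Rw^L\one_X(z)>1/(300L)\}$. By Lemma~\ref{lem-mix}(b),
$|Y_L|\le4(300L)^2\lambda^{2L}f/L^3\le e^{-10L}f$.

Let the path be $x=z_0,\dots,z_t=y$. A \emph{detour} picks a random word
$b$ of length $L$. It goes from $x$ to $xb$ on the right, follows the left
path $z_0b,\dots,z_tb$, and returns from $yb$ to $y$ on the right. Under
our hypotheses, each of the three parts meets $X$ with probability at most
$1/100$.

Send the value along $10L$ independent detours, using
Lemma~\ref{lem-guard} with $M=L^3$, and let $y$ take the median. This works
unless at least half of the detours meet $X$, which has probability at most
$2^{10L}(0.03)^{5L}\le e^{-10L}$. The cost is polynomial in $L$.
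\end{proof}

A \emph{junction of size $L$} at a node $g$ has at most $L$ senders and at
most $L$ receivers. Each of them sits at a node $ag$, where $a$ is a random
word of some fixed length at most $L$. These words may depend on one
another. Every sender transmits its value to every receiver by
Lemma~\ref{lem-short}, with fresh coins, along the left path through $g$.
This takes at most $L^{\kappa+2}$ messages. The junction \emph{fails} if
some transmission with both ends outside $D$ does not work.

\begin{lemma}\label{lem-junction}
There is a set $J_L$ with $|J_L|\le e^{-5L}f$ such that a junction of size
$L$ at any node outside $J_L$ fails with probability at most $e^{-L}$.
\end{lemma}
\begin{proof}
Let $J_L=\{g:\sum_{t=0}^L\Lw^t\one_{Y_L}(g)>e^{-4L}\}$.
Lemma~\ref{lem-mix}(a) gives the bound on its size. If $g\notin J_L$, the
probability that one of the left paths meets $Y_L$ is at most $2Le^{-4L}$.
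If none does, the junction fails with probability at most $L^2e^{-10L}$.
The sum is at most $e^{-L}$.
\end{proof}

\subsubsection{Cables}
\label{sec-cables}

We now carry a value over a long distance. Our aim is to use $O(w)$
messages per step, with a probability $e^{-\Omega(w)}$ of serious damage.

Let $r$ be a large integer constant and put $r_i=r+i$. For $i\ge1$ let
\[
m_i\in\{r_i^3,\,2r_i^3\},\qquad \gamma_i=r_i^{-2},\qquad
K_i=r_i^{4\kappa+12}.
\]
The choice between the two values of $m_i$ will be made later. For $i\ge0$
define
\[
w_i=\prod_{t=1}^im_t,\qquad T_i=\prod_{t=1}^iK_t,\qquad L_i=rw_i,\qquad
\theta_i=w_i\prod_{t=1}^i(1-2\gamma_t),
\]
and for $i\ge1$ let $\ell_i=L_i-L_{i-1}\ge L_i/2$. Since
$\sum_t2\gamma_t\le2/r$ and $r_t^3\le m_t\le r_t^4$, we have
\begin{equation}\label{eq-params}
w_i/2\le\theta_i\le w_i,\qquad w_i^{\kappa+3}\le T_i\le w_i^{2\kappa+4}.
\end{equation}
We use levels $0,\dots,k$, and we take $Q=w_k$.

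The \emph{trimmed mean} of $m_i$ numbers discards the $\gamma_im_i$ largest
and the $\gamma_im_i$ smallest, and averages the rest. Note that
$\gamma_im_i$ is an integer and is at least $r_i$. Let $\Phi_0$ be the
identity. Let $\Phi_i$ split its $w_i$ arguments into $m_i$ blocks, apply
$\Phi_{i-1}$ to each block, and return the trimmed mean of the results.
Each $\Phi_i$ is nondecreasing and commutes with $y\mapsto1-y$.

A \emph{route} is a path of right edges. Multiplying all its nodes on the
left by a fixed word gives another route. A \emph{cable of level $i$} runs
along a route of $T_i$ edges and has $w_i$ input slots and $w_i$ output
slots. A cable of level $0$ forwards a value across its one edge. A cable
of level $i\ge1$ consists of $m_i$ independent \emph{strands}, each built
as follows.
\begin{enumerate}
\item Multiply the route on the left by a random word of length $\ell_i$.
\item Cut the new route into $K_i$ pieces of $T_{i-1}$ edges, and run an
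independent cable of level $i-1$ along each piece.
\item Between consecutive pieces, place a junction of size $L_{i-1}$. Its
senders are the output slots of one cable and its receivers are the input
slots of the next. Each receiver applies $\Phi_{i-1}$ to the values it gets
and rounds to the nearest multiple of $1/Q$, with a fixed rule for ties.
\end{enumerate}
The input slots of the cable are those of the first pieces of its strands.
The output slots are those of the last pieces, grouped into blocks by
strand. Each slot is reached from an end of the route by a random left word
of length $\ell_1+\dots+\ell_i\le L_i$, so the junctions in step 3 fit our
definition.

\begin{lemma}\label{lem-cost}
A cable of level $i$ uses $O(w_iT_i)$ messages and $O(T_i)$ rounds,
uniformly in $i$.
\end{lemma}
\begin{proof}
By (\ref{eq-params}), a junction of size $L_i$ uses at most
$\xi_i=r^{\kappa+2}T_i/w_i$ messages and rounds. If $C_i$ is the number of
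messages and $\tau_i$ the number of rounds, then
\[
C_i\le m_iK_i(C_{i-1}+\xi_{i-1}),\qquad
\tau_i\le K_i(\tau_{i-1}+\xi_{i-1}).
\]
So both $C_i/(w_iT_i)$ and $\tau_i/T_i$ grow by at most
$r^{\kappa+2}/w_{i-1}$ at level $i$. These increments have a bounded sum.
\end{proof}

Define the sets that a route should avoid by
\[
Z_0=D\cup J_{L_0},\qquad
Z_i=J_{L_i}\cup\{g:\Lw^{\ell_i}\one_{Z_{i-1}}(g)>e^{-L_{i-1}/2}\}.
\]
Once $r$ is fixed, we set $\epsilon=\min\{10^{-5},e^{-r/2}/262\}$. We have
$|Z_0|\le131f$, and we claim that
\begin{equation}\label{eq-Z}
|Z_i|\le e^{-L_i}f\qquad(i\ge1).
\end{equation}
Indeed, $2|Z_{i-1}|/n\le e^{-L_{i-1}/2}$, by the choice of $\epsilon$ when
$i=1$ and by induction afterwards. So Lemma~\ref{lem-mix}(b) gives
$|Z_i|\le e^{-5L_i}f+4\lambda^{L_i}e^{L_{i-1}}\cdot131f\le e^{-L_i}f$.

Let $\sigma\in\{0,1\}$ be the bit being sent. The \emph{error} of a value
$y$ is $|y-\sigma|$. The \emph{output error} of a cable of level $i$ is
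$\Phi_i$ applied to the errors in its output slots, where a slot at a node
of $D$ counts as having error $1$. If the junction after the cable does not
fail, each receiver outside $D$ computes a value of $\Phi_i$ whose error is
at most the output error. This follows from the monotonicity and symmetry
of $\Phi_i$.

\begin{lemma}\label{lem-cable}
Let $r$ be a large enough absolute constant. Suppose that the route of a
cable of level $i\le k$ avoids $Z_i$. Then there is a random variable
$\Delta\in[0,1]$, determined by $F$, the route and the coins of the cable,
with the following properties.
\begin{enumerate}
\item[(a)] Let $y\ge0$ be a multiple of $1/Q$. If every input slot outside
$D$ starts with error at most $y$, the output error is at most $y+\Delta$,
for either bit and any behavior of $F$.
\item[(b)] $\E\bigl[e^{\theta_i\Delta}\one_{\Delta>0}\bigr]\le e^{-r_i}$.
\end{enumerate}
\end{lemma}
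\begin{proof}
We use induction on $i$. For $i=0$ both nodes are outside $D$, and we take
$\Delta=0$. For $i\ge1$, abbreviate $\theta=\theta_{i-1}$, $L=L_{i-1}$,
$m=m_i$ and $\gamma=\gamma_i$.

\emph{One strand.} Say that strand $h$ has an \emph{accident} if its route
meets $Z_{i-1}$ or one of the junctions between its pieces fails. Its route
consists of the nodes $ag$, where $g$ runs over the route of the cable and
$a$ is a random word. By the definition of $Z_i$ and
Lemma~\ref{lem-junction}, an accident has probability at most
\[
(T_i+1)e^{-L/2}+K_ie^{-L}.
\]

Condition on a word $a$ for which the route of the strand avoids $Z_{i-1}$.
The induction hypothesis gives independent variables
$\Delta^{(1)},\dots,\Delta^{(K_i)}$ for its pieces. Let $\Sigma$ be their
sum after each is rounded up to a multiple of $1/Q$. Rounding keeps a zero
at zero, and it multiplies $e^{\theta\Delta^{(t)}}$ by at most $e$, because
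$\theta\le Q$. Expanding over the nonempty sets of pieces with
$\Delta^{(t)}>0$ gives
\[
\E\bigl[e^{\theta\Sigma}\one_{\Sigma>0}\bigr]
\le(1+e^{1-r_{i-1}})^{K_i}-1.
\]

Put $\Delta_h=1$ if there is an accident, and $\Delta_h=\min\{1,\Sigma\}$
otherwise. If there is no accident, we apply (a) to the pieces in turn.
Each piece and the junction after it raise the bound on the error by at
most the rounded value of $\Delta^{(t)}$, and the new bound is again a
multiple of $1/Q$. So in all cases the last piece has output error at most
$y+\Delta_h$. Moreover,
\begin{equation}\label{eq-strand}
\E\bigl[e^{\theta\Delta_h}\one_{\Delta_h>0}\bigr]
\le e^\theta\bigl((T_i+1)e^{-L/2}+K_ie^{-L}\bigr)
+(1+e^{1-r_{i-1}})^{K_i}-1
\le\gamma/e^2.
\end{equation}
To check the last inequality, note that $\theta\le L/4$ and $r_i\le2L$. By
(\ref{eq-params}), the numbers $T_i$, $K_i$ and $1/\gamma$ are bounded by
fixed powers of $L$. Also $K_i$ and $1/\gamma$ are fixed powers of
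$r_i=r_{i-1}+1$. Since $L\ge r$ and $r_{i-1}\ge r$, one large choice of $r$
makes (\ref{eq-strand}) hold for all $i$.

\emph{All strands.} The variables $\Delta_1,\dots,\Delta_m$ are
independent. Let $\Delta$ be their trimmed mean. The trimmed mean is
nondecreasing and commutes with adding $y$, so (a) holds.

If $\Delta>0$, then more than $\gamma m$ of the $\Delta_h$ are positive. We
also have $\Delta\le\sum_h\Delta_h/((1-2\gamma)m)$, which says that
$\theta_i\Delta\le\theta\sum_h\Delta_h$. Summing over the possible sets of
strands with $\Delta_h>0$, and using (\ref{eq-strand}),
\[
\E\bigl[e^{\theta_i\Delta}\one_{\Delta>0}\bigr]
\le\sum_{t>\gamma m}\binom mt\Bigl(\frac{\gamma}{e^2}\Bigr)^t
\le\sum_{t>\gamma m}\Bigl(\frac{\gamma m}{et}\Bigr)^t
\le\sum_{t>\gamma m}e^{-t}\le e^{-r_i}.\qedhere
\]
\end{proof}

\subsubsection{Routing between arbitrary nodes}

Call a scheme \emph{monotone} if, once the coins are fixed, it follows a
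fixed schedule in which each message and the output are nondecreasing
functions of the input and of the values received earlier. We will need
this property in Section~\ref{sec-graphs}.

\begin{theorem}\label{thm-cayley}
Let $n=|\Gamma|$ be large, let $1\le j\le\sqrt{\log n}$, and let
$0\le\delta\le1/10$. Then $G_j$ has a monotone scheme that serves all but
$132|F|$ nodes with error $\delta$ whenever $|F|\le\epsilon n$. It uses
$O(B(n,2^j,\delta))$ messages of $O(\log\log\log n)$ bits and
$O(\log n/j)$ rounds. It is deterministic when $\delta=0$.
\end{theorem}
\begin{proof}
Let $k$ be the largest index with $(r_1\cdots r_k)^3\le12\ln\ln n$. For
large $n$ we have $2^k\ge r_{k+1}^3$. So by doubling the $m_i$ one at a
time we can arrange that
\[
12\ln\ln n\le w_k\le24\ln\ln n.
\]
As $Q=w_k$, each message has $O(\log\log\log n)$ bits. Also
$T_k=(\log\log n)^{O(1)}$.

\emph{One trial.} Let $T=\lceil\log n\rceil$. Every entry of $\Rw^T$ is at
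least $1/n-\lambda^T\ge1/(2n)$. Choose a uniform node $z$, and then uniform
words $b,b'$ of length $T$ subject to $ub=vb'=z$. Each of $b$ and $b'$
takes any given value with probability at most $2|S|^{-T}$. Follow $b$ from
$u$ to $z$ and then $b'$ backwards to $v$. Merge the edges of this path $j$
at a time, and add loops at $v$ until the length is a multiple of $T_k$.
The result is a route of $O(\log n/j)$ edges.

Run independent cables of level $k$ along consecutive pieces of the route.
Join them by junctions of size $L_k$ whose receivers round $\Phi_k$ to the
nearer of $0$ and $1$. One more junction, at $u$, copies the input to the
input slots of the first cable. A final junction has $v$ as its only
receiver, and $v$ rounds $\Phi_k$ in the same way. By
Lemma~\ref{lem-cost}, and since each junction costs $O(T_k)$, the trial
uses $O(w_k\log n/j)$ messages and $O(\log n/j)$ rounds.

Let $D'$ consist of $D$ and all nodes $x$ with
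$\sum_{t=0}^T\Rw^t\one_{Z_k}(x)>\ln^{-2}n$. By (\ref{eq-Z}) we have
$|Z_k|\le f\ln^{-12}n$, so Lemma~\ref{lem-mix}(a) gives $|D'|\le131f$.

Let $u,v\notin D'$. The route meets $Z_k$ with probability at most
$4\ln^{-2}n$. Suppose that it does not. Then each junction fails with
probability at most $e^{-L_k}\le\ln^{-12}n$. By
Lemma~\ref{lem-cable}(b) and (\ref{eq-params}), each cable has
\[
\Pr[\Delta\ge1/2]\le e^{-\theta_k/2}\le\ln^{-3}n.
\]
If none of these $O(\log n)$ events occurs, we can apply
Lemma~\ref{lem-cable}(a) with $y=0$ to each cable in turn. Every output
error is below $1/2$, so each junction restores the exact bit outside $D$,
and $v$ obtains it. Thus the coins of the trial are bad with probability
$O(\ln^{-2}n)\le1/\ln n$.

\emph{Error $\delta\ge n^{-5}$.} Run $M$ independent trials in parallel,
and let $v$ output the median. The coins are bad with probability at most
$2^M(\ln n)^{-M/2}$. This is at most $\delta$ for some
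$M=O(1+\log(1/\delta)/\log\log n)$. The total number of messages is
\[
O\Bigl(\frac{\log n}{j}\bigl(\log\log n+\log(1/\delta)\bigr)\Bigr)
=O(B(n,2^j,\delta)).
\]

\emph{Error $\delta<n^{-5}$.} Take the scheme with error $n^{-5}$, and toss
the coins of each ordered pair independently, once and for all. Fix $F$
with $|F|=f\le\epsilon n$. The probability that more than $f$ pairs of
nodes outside $D'$ have bad coins is at most
\[
\binom{n^2}{f+1}n^{-5(f+1)}\le n^{-3(f+1)}.
\]
The sum over all $F$ is at most $\sum_{f\ge0}n^fn^{-3(f+1)}<1$. So some
choice of coins leaves at most $|F|$ such pairs for every $F$ at once. Fix
this choice. For a given $F$, we give up $D'$ and one endpoint of each of
these pairs, which is at most $132|F|$ nodes. The rest are served with no
error.

Finally, nodes only forward values, take medians and trimmed means, and
round. Hence the scheme is monotone.
\end{proof}

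\section{Construction of graphs}
\label{sec-graphs}

Theorem~\ref{thm-cayley} applies only to certain values of $n$ and to a
small fraction of faults. We remove both restrictions by letting a
committee of constant size play each node of $G_j$. The members of a
committee may come to hold different values. Monotonicity spares us from
making them agree.

\begin{theorem}\label{thm-upper}
Fix $\alpha<1/2$ and $\eta>0$. There is a constant $d_0$ such that the
following holds for all large $n$, all $d_0\le d\le2^{\sqrt{\log n}}$ and
all $0\le\delta\le1/10$. Some $n$-node network of degree at most $d$ has a
scheme that, whenever $|F|\le\alpha n$, serves all but $\eta|F|$ of the
correct nodes with error $\delta$. The scheme uses $O(B(n,d,\delta))$
messages of $O(\log\log\log n)$ bits and $O(\log n/\log d)$ rounds. It is
deterministic when $\delta=0$.
\end{theorem}
\begin{proof}
Choose $\mu>0$ with $9\mu^2/(1/2-\alpha)^2\le\min\{\epsilon,\eta/132\}$.
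Take a $c$-regular expander on $V$ whose walk operator has norm at most
$\mu$ on functions of mean zero. By Bertrand's postulate there is a prime
$p$ with $n\le|\Gamma|=p^3-p\le9n$. Fix a map $\pi$ from $\Gamma$ onto $V$
that is at most 9-to-1, and for each $u\in V$ fix a \emph{home} in
$\pi^{-1}(u)$. The \emph{committee} of $g\in\Gamma$ is the set of $c$
neighbors of $\pi(g)$ in the expander.

Our network contains the expander. It also links every member of one
committee to every member of another whenever the two are adjacent in
$G_j$. A node sits on at most $9c$ committees, so the degree is at most
$18c^2|S|^j+c$. Take the largest $j$ for which this is at most $d$. For a
suitable $d_0$ we have $1\le j\le\log d$ and $j=\Theta(\log d)$.

To route from $u$ to $v$, simulate the protocol of
Theorem~\ref{thm-cayley} between their homes. First $u$ gives its input to
the committee of its home. Every member of a committee runs its own copy of
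the program of the simulated node. A message from $g$ to $g'$ is sent by
all members of the first committee to all members of the second, and each
recipient takes the median. At the end, $v$ takes the median of the outputs
of the committee of its home. This multiplies the number of messages by
$O(c^2)$ and adds two rounds.

Let $F'$ be the set of $g\in\Gamma$ such that at least half of the
committee of $g$ is faulty. By Lemma~\ref{lem-mix}(b),
\[
|F'|\le\frac{9\mu^2|F|}{(1/2-\alpha)^2}\le\min\{\epsilon,\eta/132\}\,|F|.
\]
So Theorem~\ref{thm-cayley} applies to $F'$, and it serves all but
$\eta|F|$ nodes of $\Gamma$. Let $u$ and $v$ be correct nodes whose homes
are served, and suppose that the coins are not bad for $F'$ and these
homes.

If the input is $0$, compare the simulation with the execution on $G_j$ in
which the nodes of $F'$ always send the value $1$. We claim that, for
$g\notin F'$, each value computed by a correct member of the committee of
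$g$ is at most the corresponding value in that execution. This follows by
induction on rounds. A median of values from a committee outside $F'$ is at
most the largest value sent by a correct member, a median of values from
any committee is at most $1$, and the scheme is monotone. The execution on
$G_j$ outputs $0$, so $v$ outputs $0$. If the input is $1$, we compare in
the same way with the execution in which the nodes of $F'$ always send $0$.
\end{proof}

\section{Conclusions and Future Work}
\label{sec-conclusions}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
Degree & Error & Messages (upper and lower bound) & Rounds\\
\hline
constant & $0$ & $\Theta(\log^2n)$ & $O(\log n)$\\
constant & $1/10$ & $\Theta(\log n\log\log n)$ & $O(\log n)$\\
\hline
$\log n$ & $0$ & $\Theta(\log^2n/\log\log n)$ & $O(\log n/\log\log n)$\\
$\log n$ & $1/10$ & $\Theta(\log n)$ & $O(\log n/\log\log n)$\\
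\hline
$d_0\le d\le2^{\sqrt{\log n}}$ & $\delta$ & $\Theta(B(n,d,\delta))$ &
$O(\log n/\log d)$\\
\hline
\end{tabular}
\caption{The cost of routing one bit when any $\alpha n$ nodes may be
Byzantine, for fixed $0<\alpha<1/2$.}
\label{table}
\end{table}

Table~\ref{table} collects the consequences of Theorems~\ref{thm-lower}
and~\ref{thm-upper}. In bounded degree, Byzantine faults need not slow
routing by more than a constant factor, but a deterministic scheme must pay
a factor of order $\log n$ in messages.

Several questions remain. Our networks are explicit, but the deterministic
scheme relies on a table of random choices, and an explicit rule would be
preferable. Our messages carry $O(\log\log\log n)$ bits, so the number of
bits is determined only up to that factor. The lower bound assumes that the
adversary sees the coins, and it does not apply to protocols with secrets
or signatures. Finally, our model is static and synchronous, and all nodes
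know which pair is communicating. It would be valuable to achieve the same
bounds while nodes join and leave.

\end{document}
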